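\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\db}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\title{On the Mergelyan property of smooth pseudoconvex domains in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\textbf{Abstract}:
Let $\Omega$ be a bounded pseudoconvex domain in $\C^2$ with smooth boundary. We show that a holomorphic function on $\Omega$ which is continuous up to the boundary is a uniform limit of holomorphic functions which are smooth up to the boundary. We then show that $\Omega$ has the Mergelyan property if and only if its closure has a Stein neighborhood basis. Both results hold in every $C^k$ norm.

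\section{Introduction}
For a bounded domain $\Omega\subset\C^n$ with smooth ($C^\infty$) boundary and $0\le k\le\infty$, put $A^k(\Omega)=\Oh(\Omega)\cap C^k(\Ob)$. Let $\Oh(\Ob)$ denote the functions holomorphic in some neighborhood of $\Ob$.

\begin{definition}
$\Omega$ has the Mergelyan property if $\Oh(\Ob)$ is uniformly dense in $A^0(\Omega)$.
\end{definition}

Henkin, Kerzman and Lieb established this property for strictly pseudoconvex domains; see the survey [7]. In [6] Diederich and Forn\ae ss constructed the worm domains. These are smooth pseudoconvex domains in $\C^2$ for which it can fail, and whose closures then have no Stein neighborhood basis. In [8] Forn\ae ss and Nagel proved the property for pseudoconvex domains in $\C^2$ with real analytic boundary. Their work and that of Beatrous and Range [1] also treats domains with a transversal holomorphic vector field near the weakly pseudoconvex points. Related criteria for Stein neighborhoods were found by Bedford and Forn\ae ss [2]. For domains of finite type in $\C^2$ one can patch local approximations with sup-norm estimates for $\db$, such as those of Range [13]. However, Berndtsson [3] showed that such estimates fail on general smooth pseudoconvex domains in $\C^2$.

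Two questions on smooth bounded pseudoconvex domains go back to this work (see [7] for the history). Is $A^\infty(\Omega)$ always dense in $A^0(\Omega)$? Does a Stein neighborhood basis of $\Ob$ suffice for the Mergelyan property? To our knowledge both have remained open for every $n\ge2$. We answer them for $n=2$.

\begin{theorem}
Let $\Omega\subset\C^2$ be a bounded pseudoconvex domain with smooth boundary. Then $A^\infty(\Omega)$ is dense in $A^k(\Omega)$, in the $C^k(\Ob)$ norm, for every integer $k\ge0$.
\end{theorem}

\begin{theorem}
For such a domain the following are equivalent:
\begin{itemize}
\item[(i)] $\Ob$ has a basis of Stein neighborhoods;
\item[(ii)] $\Oh(\Ob)$ is dense in $A^k(\Omega)$ for every integer $k\ge0$;
\item[(iii)] $\Omega$ has the Mergelyan property.
\end{itemize}
\end{theorem}

Nothing is assumed about the weakly pseudoconvex points, or about the shape of the neighborhoods in (i). By the Oka--Weil theorem, it follows that polynomials are dense in $A^0(\Omega)$ for every smoothly bounded domain in $\C^2$ with polynomially convex closure. We make no claim for $n\ge3$.

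Our proofs resemble the patching scheme by which Yu [15], following Kerzman--Rosay [11], Demailly [5] and others, constructed plurisubharmonic (psh) exhaustions of H\"older domains. One translates locally in a transversal direction by every small amount $t$. The mismatch between different directions is bounded independently of $t$, and is absorbed by a large multiple of $|z|^2$. Then the scales $t$ are combined with suitable weights. We translate holomorphic functions instead of boundary distances, and for Theorem 2 we adapt the idea of patching translates.

For Theorem 1 we cancel the mismatch to high order, so that no sup-norm estimate is needed, and we combine the scales with the weight $t^{s-1}$. This is an elementary version of the complex powers used in microlocal analysis. For Theorem 2 we build Stein neighborhoods which are stable under inward translations, and we patch along a geometric sequence of scales, as in a Nash--Moser iteration. We also borrow Kohn's method of weights [12], almost holomorphic extension as in H\"ormander--Wermer [10], and the idea behind the analytic multifunctions of Oka and S\l odkowski.

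\section{Proof of Theorem 1}

We use two known facts about a smooth bounded pseudoconvex domain. Here $W^l$ is the $L^2$ Sobolev space of integer order $l\ge0$. See [12], [4] and [14, Chapter 5].
\begin{itemize}
\item[(K)] There is a bounded linear operator $\mathcal K$ from the $\db$-closed $(0,1)$-forms with coefficients in $W^l(\Omega)$ to $W^l(\Omega)$, with $\db\mathcal Kg=g$.
\item[(C)] $A^\infty(\Omega)$ is dense in $\Oh(\Omega)\cap W^l(\Omega)$.
\end{itemize}

Let $M=\partial\Omega$, and let $\rho\in C^\infty(\C^2)$ be a defining function which equals $1$ outside a large ball. Subscripts on $\rho$ denote complex partial derivatives. Near $M$ put
\[
\nu=\frac{(\rho_{\bar1},\rho_{\bar2})}{|\rho_1|^2+|\rho_2|^2},\qquad L=(\rho_2,-\rho_1),\qquad \lambda=\sum\rho_{j\bar k}L_j\bar L_k .
\]
We regard $\nu,L$ both as $\C^2$-valued maps and as $(1,0)$ vector fields. Then $\nu\rho=1$, $L\rho=0$, $\det(L,\nu)=1$, and $\lambda\ge0$ on $M$. Define smooth $(0,1)$-forms $\alpha,\beta,\gamma,\eta$ by
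\begin{equation}\label{frame}
\db\nu=\alpha\nu+\beta L,\qquad \db L=\gamma\nu+\eta L .
\end{equation}
Differentiating $L\rho=0$ gives $\gamma(\bar L)=-\lambda$. Put $\kappa=\eta(\bar L)$ and $H\phi=\sum\phi_{j\bar k}L_j\bar L_k$. For every smooth function $\phi$ we have
\begin{equation}\label{hess}
\bar LL\phi=H\phi+(\kappa L-\lambda\nu)\phi,\qquad
L\bar L\phi=H\phi+(\bar\kappa\bar L-\lambda\bar\nu)\phi .
\end{equation}

We first solve tangential equations modulo a power of the Levi form.

\begin{lemma}
Let $B$ be a smooth square matrix function and $F$ a smooth vector function on $M$. For all integers $m,k\ge1$ there are vector functions $U,G\in C^k(M)$ with $\bar LU+BU=F+\lambda^mG$.
\end{lemma}

\begin{proof}
Let $\Lambda=(1-\Delta_M)^{1/2}$ and $\|g\|_r=\|\Lambda^rg\|_{L^2(M)}$. Let $P=-\bar L+B'$ be the transpose of $\bar L+B$ for the bilinear pairing $\int_Mf\cdot g$. We claim that for every real $r$ and all smooth $f$,
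\begin{equation}\label{apriori}
\|f\|_r\le C\big(\|Pf\|_r+\|\lambda^mf\|_{r+m}\big).
\end{equation}
Given this, the Hahn--Banach theorem yields a solution with $U\in W^{-r}(M)$ and $G\in W^{-r-m}(M)$. It then suffices to take $r=-m-k-2$.

For $\tau\ge1$ and $\phi=|z|^2$, put $Z=\bar L-\tau(\bar L\phi)$ and $Y=L+\tau(L\phi)$. Then $Z^*=-Y+h$, with $h$ smooth and independent of $\tau$. By (\ref{hess}),
\[
[Z,Y]=2\tau|L|^2+\lambda(\bar\nu-\nu)-\tau\lambda(\nu\phi+\bar\nu\phi)+\kappa Y-\bar\kappa Z .
\]
The field $\bar\nu-\nu$ is tangent to $M$. Below, constants depend on $\tau$ only when indicated. The identity $\|Zg\|_0^2=\|Z^*g\|_0^2+([Z^*,Z]g,g)$ gives
\begin{multline*}
c\tau\|g\|_0^2+\|Z^*g\|_0^2\le\|Zg\|_0^2\\
+C\|g\|_0\big(\|\lambda g\|_1+\tau\|\lambda g\|_0+\|Z^*g\|_0+\|Zg\|_0+\|g\|_0\big).
\end{multline*}
Since $\tau\|\lambda g\|_0\le\|\lambda g\|_1+C\tau^2\|g\|_{-1}$, we obtain the case $r=0$ of
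\begin{equation}\label{weighted}
\sqrt\tau\,\|g\|_r\le C\big(\|Zg\|_r+\|\lambda g\|_{r+1}+\|g\|_r\big)+C_\tau\|g\|_{r-1}.
\end{equation}
For general $r$, apply that case to $\Lambda^rg$. The commutator of $\Lambda^r$ with $\bar L$ has order $r$, and its commutators with the functions $\lambda$ and $\bar L\phi$ have order $r-1$. So (\ref{weighted}) holds for all $r$.

Next put $a_j=\|\lambda^jg\|_{r+j}$. For $j\ge1$ and $Q=\Lambda^{2r+2j}$,
\[
a_j^2=(Q\lambda^{j+1}g,\lambda^{j-1}g)+([\lambda,Q]\lambda^jg,\lambda^{j-1}g)\le a_{j+1}a_{j-1}+Ca_ja_{j-1}.
\]
By induction on $j$, we get $a_j\le\epsilon a_{j+1}+C_\epsilon a_0$ for every $\epsilon>0$. Hence $a_1\le C(a_m+a_0)$. Insert this in (\ref{weighted}) with $g=e^{\tau\phi}f$, for which $Zg=-e^{\tau\phi}Pf+B'g$. Fixing $\tau$ large, we find
\begin{equation}\label{compact}
\|f\|_r\le C\big(\|Pf\|_r+\|\lambda^mf\|_{r+m}+\|f\|_{r-1}\big).
\end{equation}

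Let $\mathcal N$ be the space of $W^r$ limits of smooth $f_i$ with $\|Pf_i\|_r+\|\lambda^mf_i\|_{r+m}\to0$. By (\ref{compact}) and Rellich's lemma, $\mathcal N$ is finite dimensional, and (\ref{apriori}) holds if $\mathcal N=0$. Multiplication by $z_1$ or $z_2$ commutes with $P$, so it preserves $\mathcal N$. If $\mathcal N\ne0$, these two multiplications have a common eigenvector $f$, and $f$ is supported at a single point. Thus $f$ is a combination of derivatives of a Dirac mass, of exact order $d$ say. As $\bar L$ vanishes nowhere, $Pf$ has exact order $d+1$. This contradicts $Pf=0$.
\end{proof}

Now let $p$ be an indeterminate. On polynomials in $p$ whose coefficients are functions or forms near $M$, define
\[
D=\db+\Theta\wedge\frac{\partial}{\partial p},\qquad \Theta=\gamma+(\eta-\alpha)p-\beta p^2 .
\]
For a constant linear form $\xi$ on $\C^2$, put $p_\xi=\xi(L)/\xi(\nu)$. By (\ref{frame}), $\db p_\xi=\Theta(p_\xi)$ and $\db\log\xi(\nu)=\alpha+\beta p_\xi$. So the substitution $p=p_\xi$ turns $D$ into $\db$. At a given point $p_\xi$ can take any value. Therefore
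\begin{equation}\label{closed}
D^2=0,\qquad D(\alpha+\beta p)=0 .
\end{equation}
The form $\alpha+\beta p$ will be the mismatch caused by the varying direction of translation. The next lemma cancels it.

\begin{lemma}
For all $N,l\ge1$ there are a function $u$ and a $(0,1)$-form $E'$, both polynomial in $p$ with $C^{l+1}$ coefficients near $M$, such that
\begin{equation}\label{symbol}
Du-\alpha-\beta p\equiv\rho^NE'\pmod{p^N}.
\end{equation}
\end{lemma}

\begin{proof}
Write $E=Du-\alpha-\beta p$. We modify $u$ in $3N$ steps, each of which loses a bounded number of derivatives. This loss is harmless, because $k$ in Lemma 1 is arbitrary.

First we work on $M$. For $u=\sum_{j<2N}u_jp^j$, the coefficients of $1,\dots,p^{2N-1}$ in $E(\bar L)$ form a vector $\bar LU+BU-F$, where $U=(u_j)$ and $B,F$ are smooth. By Lemma 1 we can make them all divisible by $\lambda^{4N}$. Suppose that those of index less than $j$ vanish, that the others are divisible by $\lambda^{4N-2j}$, and that the $j$-th is $\lambda^{4N-2j}G$. Add
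\[
(j+1)^{-1}\lambda^{4N-2j-1}G\,p^{j+1}
\]
to $u$. Since $\Theta(\bar L)=-\lambda+O(p)$, this removes the $j$-th coefficient, and the later ones remain divisible by $\lambda^{4N-2j-2}$. After $2N$ steps, $E(\bar L)\equiv0\pmod{p^{2N}}$ on $M$. Extend $u$ to a neighborhood of $M$.

Suppose now that, modulo $p^{2N-j}$, we have $E\equiv\rho^jE'$ with $E'(\bar L)\equiv0$ on $M$. This holds for $j=0$. Then $E'\equiv h\db\rho$ on $M$, where $h=E'(\bar\nu)$. Subtracting $\rho^{j+1}h/(j+1)$ from $u$, we get $E\equiv\rho^{j+1}E''\pmod{p^{2N-j}}$. By (\ref{closed}), $DE=0$, so
\[
(j+1)\db\rho\wedge E''+\rho DE''\equiv0\pmod{p^{2N-j-1}}.
\]
Thus $E''(\bar L)\equiv0\pmod{p^{2N-j-1}}$ on $M$, which is the hypothesis for $j+1$. At $j=N$ we have (\ref{symbol}).
\end{proof}

Fix $f\in A^k(\Omega)$. Put $l=k+3$, so that $W^l(\Omega)\subset C^k(\Ob)$, and take $u$ from Lemma 2 with $N=2l+1$. Let $V=\{-t_0\le\rho\le0\}$ with $t_0>0$ small. By Taylor's formula there is $c>0$ such that
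\[
\rho(z-t\nu(z)+yL(z))\le-\tfrac12(t+|\rho(z)|)
\]
for $z\in V$, $0<t\le t_0$ and $y\in\C$ with $|y|^2\le c(t+|\rho(z)|)$. Consider the translates
\[
F(z,t,y)=f(z-t\nu(z)+yL(z)),\qquad F_j(z,t)=\partial_y^jF(z,t,0).
\]
Apply Cauchy's estimates, first to $f$ and then in $y$. They show that a real $z$-derivative of $F_j$ of order $i$ is bounded by $C(t+|\rho|)^{-j/2-\max(i-k,0)}$. Therefore
\begin{equation}\label{cauchy}
\begin{gathered}
\|F_j(\cdot,t)\|_{C^k(V)}+\|\rho^NF_j(\cdot,t)\|_{C^l(V)}\le Ct^{-j/2},\\
\|F_j(\cdot,t)\|_{C^l(V)}\le Ct^{-j/2-l}.
\end{gathered}
\end{equation}
We combine the scales by setting, for $\re s>0$,
\[
I_j(z,s)=\frac1{\Gamma(s+j)}\int_0^{t_0}t^{s+j-1}F_j(z,t)\,dt .
\]
In what follows $s\to0$ along the positive real axis. By (\ref{cauchy}) we have:
\begin{itemize}
\item[(a)] $I_j$ is a holomorphic function of $s$ with values in $C^k(V)$, and $\rho^NI_j$ is one with values in $C^l(V)$. Both are bounded as $s\to0$.
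\item[(b)] If $j\ge N$, then $I_j$ is holomorphic with values in $C^l(V)$, and bounded there as $s\to0$.
\item[(c)] If $\re s>l$, then $I_j\in C^l(V)$ for every $j$.
\item[(d)] As $s\to0$, $I_0\to f$ in $C^k(V)$, and in $C^l$ on compact subsets of $V\cap\Omega$. Indeed, the positive measures $t^{s-1}dt/\Gamma(s)$ on $[0,t_0]$ tend to the Dirac mass at $0$.
\end{itemize}

Since $f$ is holomorphic, (\ref{frame}) gives $\db_zF=(t\alpha-y\gamma)\partial_tF+(y\eta-t\beta)\partial_yF$. Hence
\[
\db F_j=t\alpha\,\partial_tF_j-j\gamma\,\partial_tF_{j-1}+j\eta F_j-t\beta F_{j+1}.
\]
Integrating by parts in $t$, we get on $V\cap\Omega$
\begin{equation}\label{recur}
\db I_j=j\gamma I_{j-1}+\big(j\eta-(s+j)\alpha\big)I_j-(s+j)\beta I_{j+1}+R_j,
\end{equation}
where
\[
R_j=\frac{t_0^{s+j}\alpha F_j(\cdot,t_0)-jt_0^{s+j-1}\gamma F_{j-1}(\cdot,t_0)}{\Gamma(s+j)}.
\]
Each $R_j$ is entire in $s$ with values in $C^l(V)$, and $R_0=0$ at $s=0$. Apart from $R_j$, the right side of (\ref{recur}) is $(D-s\alpha-s\beta p)p^j$ with each $p^i$ replaced by $I_i$.

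Let $\sum_{j\le N}c_j(z,s)p^j$ be the Taylor polynomial of $e^{su}$ in $p$, and write
\[
(D-s\alpha-s\beta p)\sum_{j=0}^Nc_jp^j=\sum_{j=0}^{N+1}E_jp^j .
\]
The $c_j$ and $E_j$ are entire in $s$ with values in $C^l(V)$. At $s=0$ we have $c_0=1$, while the other $c_j$ and all the $E_j$ vanish. By (\ref{symbol}),
\[
\sum E_jp^j\equiv s\rho^NE'e^{su}\pmod{p^N}.
\]
So for $j<N$ the form $E_j$ is $s\rho^N$ times an entire $C^l(V)$-valued function of $s$. By (\ref{recur}),
\[
\db\sum_{j=0}^Nc_jI_j=\sum_{j=0}^{N+1}E_jI_j+\sum_{j=0}^Nc_jR_j .
\]
By (a) and (b), this form is holomorphic in $s$ with values in $C^l(V)$, and it tends to $0$ there as $s\to0$.

Choose $\chi\in C^\infty(\Ob)$ with $0\le\chi\le1$, equal to $1$ near $M$ and supported in $\{\rho>-t_0\}$. Put
\[
f_s=\chi\sum_{j=0}^Nc_jI_j+(1-\chi)f,\qquad h_s=f_s-\mathcal K\db f_s .
\]
The form $\db f_s$ contains the additional term $(\sum c_jI_j-f)\db\chi$, which is covered by (a) and (d). Thus $\db f_s$ is holomorphic in $s$ with values in $C^l(\Ob)$, and tends to $0$ there as $s\to0$. It follows that $s\mapsto h_s$ is a holomorphic map from $\{\re s>0\}$ to $A^k(\Omega)$, and that $h_s\to f$ in $A^k(\Omega)$.

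Let $\mu$ be a continuous linear functional on $A^k(\Omega)$ which vanishes on $A^\infty(\Omega)$. If $\re s>l$, then $h_s\in\Oh(\Omega)\cap W^l(\Omega)$ by (c), so $\mu(h_s)=0$ by (C). By the identity theorem, $\mu(h_s)=0$ whenever $\re s>0$. Letting $s\to0$ gives $\mu(f)=0$. Theorem 1 now follows from the Hahn--Banach theorem.

\section{Proof of Theorem 2}

Let $W=\{z\in M:\lambda(z)=0\}$. If $W$ is empty, the next lemma is not needed, and in the proof of Lemma 4 one takes $O=\emptyset$ and $\chi=0$. For positive constants $\omega,A,K$, put $\psi=1+|z|^2+K\rho^2$. For $z$ near $M$ define the cone
\[
\Gamma_z=\big\{e^x(\nu(z)+qL(z)):\ x,q\in\C,\ |\im x|\le\omega\psi(z),\ |q|\le e^{A\psi(z)}\big\}.
\]

\begin{lemma}
There are $\omega,A,K,r>0$, a neighborhood $O$ of $W$ in $\C^2$ and a compact set $Q\subset\Omega$ with the following properties.
\begin{itemize}
\item[(1)] If $z_0\in O$ and $v_0\in\Gamma_{z_0}$, there is a holomorphic map $v$ near $z_0$ with $v(z_0)=v_0$ and $v(z)\in\Gamma_z$.
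\item[(2)] Let $z,z-w\in O$, where $|w-t\nu(z)|\le rt$ and $0<t\le r$. If $v\in\Gamma_{z-w}\cup\{0\}$ and $|v|\le r$, then $v+w\in\Gamma_z$.
\item[(3)] If $z\in O$, $v\in\Gamma_z$ and $r/2\le|v|\le2r$, then $\rho(z-sv)$ is strictly decreasing in $s\in[0,1]$, and $z-v\in Q$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $\omega$ with $\omega(1+|z|^2)<\pi/4$ on $M$. We shall take $O$ so small that $\omega\psi<\pi/4$ there. If $v=e^x(\nu+qL)$ is holomorphic, then (\ref{frame}) gives
\begin{equation}\label{xq}
\db x=-\alpha-q\gamma,\qquad \db q=-\beta+(\alpha-\eta)q+\gamma q^2 .
\end{equation}
So the purely antiholomorphic derivatives of $x,q$ at $z_0$ are determined by $z_0$ and $q(z_0)$. Their purely holomorphic derivatives of orders one and two can be prescribed freely, by taking for $v$ a suitable quadratic polynomial with $v(z_0)=v_0$.

For (1) we need the functions
\[
P_\pm=\omega\psi\pm\im x,\qquad P_0=A\psi-\log|q|
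\]
to be nonnegative near $z_0$. Only those which vanish at $z_0$ matter, and at most one of $P_\pm$ does. Prescribe the holomorphic derivatives so that these functions have no pure derivatives of order one or two at $z_0$. If $P_0(z_0)=0$, this requires
\begin{equation}\label{dq}
\partial\log q=2A\,\partial\psi-\overline{\db\log q}\quad\text{at }z_0 .
\end{equation}
Otherwise choose $\partial q(z_0)=0$. It remains to make the complex Hessians of the vanishing functions positive definite at $z_0$. By (\ref{xq}), these Hessians depend only on $z_0$, $q(z_0)$ and $\partial q(z_0)$. For each of the two choices of $\partial q(z_0)$, they are therefore continuous in $(z_0,q(z_0))$. By compactness it suffices to treat $z_0\in W$.

At such a point $\lambda|_M$ has a minimum. So $\lambda=L\lambda=0$ and $\nu\lambda$ is real at $z_0$. By (\ref{hess}) and (\ref{xq}), we have there
\[
Hx=(L-\bar\kappa)\big(-\alpha(\bar L)+q\lambda\big)=-(L-\bar\kappa)\big(\alpha(\bar L)\big).
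\]
This number does not depend on $v$, and we claim that it is real. Make an affine change of coordinates of determinant one so that $L(z_0)=(1,0)$ and $\nu(z_0)=(0,1)$. This does not change the formula for $\lambda$. Take $v=(0,1)$, so that $x=\log\rho_2$. At $z_0$ we have $\rho_1=\rho_{1\bar1}=0$ and $\rho_2=1$, and hence
\[
Hx=\rho_{21\bar1}-\rho_{21}\rho_{2\bar1},\qquad
\nu\lambda=\rho_{21\bar1}-\rho_{21}\rho_{2\bar1}-|\rho_{2\bar1}|^2 .
\]
This proves the claim. It follows that $HP_\pm=\omega|L|^2>0$.

If $P_0(z_0)=0$, then $|q|\ge e^A$ at $z_0$. By (\ref{xq}) and (\ref{dq}), $|\bar L\log q|\le C$ and $|L\log q|\le CA$ there, for $A\ge1$. Thus
\[
H\log q=(L-\bar\kappa)\big(-\beta(\bar L)/q+(\alpha-\eta)(\bar L)-\lambda q\big)=O(1+Ae^{-A}),
\]
with constants independent of $A$ and $K$. Fix $A$ so large that $HP_0>0$. At points of $M$, the only effect of $K$ is to add $2K\omega|\partial\rho|^2$ or $2KA|\partial\rho|^2$ to the Hessians. They form a compact family, and they are positive on $\ker\partial\rho$. So they are positive definite for large $K$, and (1) follows.

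For (2), write $v=X\nu(z-w)+YL(z-w)$. Then
\[
v+w=(X+t+O(rt))\,\nu(z)+(Y+O(rt))\,L(z).
\]
The cones, together with the origin, are defined by $|\im X|\le\tan(\omega\psi)\re X$ and $|Y|\le e^{A\psi}|X|$. Replacing $X$ by $X+t$ increases the right sides by at least $t\tan\omega$ and $t/\sqrt2$. All other changes, including those caused by $\psi$, are $O(rt)$. So (2) holds for small $r$.

Finally, $\re\partial\rho_z(v)\ge c|v|$ on $\Gamma_z$ with a fixed $c>0$. This gives (3) after decreasing $r$ and then shrinking $O$.
\end{proof}

We use the cones to improve a given neighborhood basis. To obtain both directions of Theorem 2, we allow neighborhoods with several sheets. Consider the following condition.
\begin{itemize}
\item[(R)] For every $\epsilon>0$ there are a Stein Riemann domain $\pi:X\to\C^2$ with $\pi(X)\subset\{\rho<\epsilon\}$, and a holomorphic section $\sigma$ of $\pi$ over a neighborhood of $\Ob$.
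\end{itemize}
Recall that $-\log\delta_X$ is psh on a Stein Riemann domain, where $\delta_X$ is the boundary distance [9, Section 5.4].

\begin{lemma}
Assume {\rm(R)}. Then there is $c>0$ such that $\Ob$ has a basis of pseudoconvex neighborhoods $U\subset\C^2$ satisfying
\begin{equation}\label{cone}
z\in U,\quad \rho(z)>-c,\quad |w-t\nu(z)|\le ct,\quad 0<t\le c\quad\Longrightarrow\quad z-w\in U .
\end{equation}
\end{lemma}

\begin{proof}
Take $X$ as in (R), with $\epsilon$ small. For $(z,v)$ as in Lemma 3(3), try to lift the segment $[z,z-v]$ to a path in $X$ ending at $\sigma(z-v)$. If the lift exists, let $\varphi(z,v)$ be the maximum of $-\log\delta_X$ on the union of the lift and $\sigma(Q)$. Otherwise put $\varphi(z,v)=+\infty$. By (3), $\varphi$ depends on $v$ only through $v/|v|$.

If a segment lifts with $\delta_X\ge a$, then a segment at a small distance $b<a$ from it lifts with $\delta_X\ge a-b$. Hence $e^{-\varphi}$ is continuous. Put
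\[
\Phi(z)=\max\{\varphi(z,v):v\in\Gamma_z,\ |v|=r\},\qquad U'=\{z\in O:\Phi(z)<\infty\}.
\]
The cones vary continuously, so $e^{-\Phi}$ is continuous. Thus $U'$ is open, and $\Phi\to\infty$ at $O\cap\partial U'$. Moreover $\Ob\cap O\subset U'\subset\{\rho<\epsilon\}$.

Given $z_0\in U'$, take $v_0$ attaining the maximum, and $v(z)$ from (1). For fixed $s$, the lift of $z-sv(z)$ is holomorphic in $z$ near $z_0$. So $\varphi(z,v(z))$ is a psh minorant of $\Phi$ which equals $\Phi$ at $z_0$. Therefore $\Phi$ is psh, and $U'$ is locally pseudoconvex in $O$.

Let $z\in U'$. The lifted segments define a continuous section of $\pi$ over
\[
\{z-v:v\in\Gamma_z,\ |v|\le2r\}.
\]
By (3), it equals $\sigma$ at the points of this set which lie in $\Omega$. Suppose that $w$ is as in (2) and $|w|\le r$. Then this set contains every segment used in the definition of $\Phi(z-w)$. Hence $z-w\in U'$.

Now we patch $U'$ with a neighborhood of the strictly pseudoconvex points. Independently of $\epsilon$, fix open sets $W\subset O_1\subset\subset O_2\subset\subset O$, and $\chi\in C_c^\infty(O_2)$ with $0\le\chi\le1$ and $\chi=1$ on $O_1$. Choose $0<\epsilon'<\epsilon$ with $\{\rho\le\epsilon'\}\cap\overline{O_2}\subset U'$. Put
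\[
G=\{\rho-2\epsilon\chi<\epsilon'\},\qquad U=(G\cap U'\cap O_2)\cup(G\setminus\supp\chi).
\]
Then $\Ob\subset U\subset\{\rho<3\epsilon\}$. The set $U$ coincides with $U'$ in $O_1$, with $G\cap U'$ in $O_2$, and with $G$ outside $\supp\chi$. For small $\epsilon$, $\partial G$ is strictly pseudoconvex outside $O_1$. So $U$ is locally pseudoconvex, and hence pseudoconvex.

Take $c$ small, independently of $\epsilon$. The translations in (\ref{cone}) decrease $\rho-2\epsilon\chi$, so $z-w\in G$. If $z-w\in\supp\chi$, then $z\in O_2$, so $z\in U'$ and $z-w\in U'$. This proves (\ref{cone}).
\end{proof}

The distance from $\Omega$ to $\partial U$ may be arbitrarily small compared with $\epsilon$, so interior estimates do not suffice. We patch translates once more, to get an estimate which is uniform in $U$.

\begin{lemma}
Fix a small $c>0$ and an integer $m\ge1$. There are $C,\epsilon_0>0$ with the following property. Let $U$ be a pseudoconvex open set satisfying {\rm(\ref{cone})}, with $\Ob\subset U\subset\{\rho<\epsilon_0\}$. Then for every smooth $\db$-closed $(0,1)$-form $g\in W^m(U)$ there is $u$ with
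\[
\db u=g,\qquad \|u\|_{W^{m-1}(U)}\le C\|g\|_{W^m(U)} .
\]
\end{lemma}

\begin{proof}
By (\ref{cone}) we can choose finitely many $\chi_j\in C_c^\infty(\C^2)$, balls $B_j$ and $\epsilon_0,t_*>0$, all independent of $U$, such that $\sum\chi_j=1$ on $\{\rho<\epsilon_0\}$ and
\[
z-tw\in U\qquad\text{for }z\in U\cap\supp\chi_j,\ w\in B_j,\ 0\le t\le t_* .
\]
Near a point $z_j\in M$ one takes $B_j=B(\nu(z_j),c/2)$. Choose $\phi_j\in C_c^\infty(B_j)$ with integral one and with vanishing moments of orders $1,\dots,m-1$. Put
\[
S_tu(z)=\sum_j\chi_j(z)\int u(z-tw)\phi_j(w)\,dw .
\]
Let $S_t'$ be the same expression with $\db\chi_j$ in place of $\chi_j$. Then $\db S_tu=S_t\db u+S_t'u$, where $S_t$ acts on forms coefficientwise.

In this proof, $\|u\|_i$ is the sum of the $L^2(U,e^{-\tau|z|^2})$ norms of the derivatives of $u$ of order at most $i$. Let $\tau\ge1$ and $0<t\le\min(t_*,1/\tau)$. The translations then change the weight by a bounded factor. For $0\le i\le m$ we get
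\begin{equation}\label{smoothing}
\begin{gathered}
\|S_tu\|_i+\|S_t'u\|_i\le Ct^{-i}\|u\|_0,\\
\|S_tg\|_m\le C\|g\|_m,\qquad \|g-S_tg\|_0\le Ct^m\|g\|_m,
\end{gathered}
\end{equation}
with $C$ independent of $U,\tau,t$. The last inequality follows from Taylor's formula on the segments $[z,z-tw]\subset U$.

Put $t_i=\theta^i\min(t_*,1/\tau)$, where $0<\theta<1$ and $\tau$ will be chosen below. Start with $g_0=g$. Given the smooth $\db$-closed form $g_i$, H\"ormander's theorem [9, Lemma 4.4.1] provides $u_i$ with $\db u_i=g_i$ and $\|u_i\|_0\le C\tau^{-1/2}\|g_i\|_0$. Define
\[
g_{i+1}=g_i-\db S_{t_{i+1}}u_i=(g_i-S_{t_{i+1}}g_i)-S'_{t_{i+1}}u_i .
\]
By (\ref{smoothing}), the numbers $N_i=\|g_i\|_0+t_i^m\|g_i\|_m$ satisfy
\[
N_{i+1}\le C(\theta^m+\tau^{-1/2})N_i .
\]
Fix $\theta$ with $2C\sqrt\theta\le1$, and take $\tau=\theta^{-2m}$. Then $N_i\le\theta^{(m-1/2)i}N_0$, and
\[
\|S_{t_{i+1}}u_i\|_{m-1}\le Ct_{i+1}^{1-m}N_i\le C'\theta^{i/2}N_0 .
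\]
So $u=\sum_iS_{t_{i+1}}u_i$ converges in $W^{m-1}(U)$, and $\db u=g$ because $g_i\to0$ in $L^2$. Since $\tau$ is now fixed independently of $U$, the estimate follows.
\end{proof}

We now show that (R) implies (ii). By Theorem 1 it suffices to approximate a function $f\in A^\infty(\Omega)$ in $C^k(\Ob)$. Extend it to $\tilde f\in C_c^\infty(\C^2)$, and let $m=k+4$. The form $g=\db\tilde f$ vanishes on $\Ob$ with all its derivatives. Hence $\|g\|_{W^m(U)}\to0$ as the neighborhoods $U$ of Lemma 4 shrink to $\Ob$. With $u$ from Lemma 5, the function $\tilde f-u$ is holomorphic on $U$, and
\[
\|u\|_{C^k(\Ob)}\le C\|u\|_{W^{k+3}(\Omega)}\le C'\|g\|_{W^m(U)}\to0 .
\]
This proves (ii). Clearly (i) implies (R), and (R) implies (i) by Lemma 4. Since (ii) contains (iii), it only remains to show that (iii) implies (R).

Fix $0<\epsilon<1$, and let $a$ be a point of the compact set $\{\rho=\epsilon\}$. Put $w=z-a$ and $b_j=\bar w_j/|w|^2$. The form $g=b_1\db b_2-b_2\db b_1$ is smooth on $\Ob$. It satisfies $w_1g=\db b_2$ and $w_2g=-\db b_1$, so it is $\db$-closed. Apply (K) with $l=3$. The functions
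\[
f_1=b_1+w_2\mathcal Kg,\qquad f_2=b_2-w_1\mathcal Kg
\]
belong to $A^0(\Omega)$, and $w_1f_1+w_2f_2=1$. By (iii) there are $h_1,h_2\in\Oh(\Ob)$ and $C_a>0$ such that, on $\Ob$,
\begin{equation}\label{polyhedron}
|1-w_1h_1-w_2h_2|<\tfrac12,\qquad |h_1|<C_a,\qquad |h_2|<C_a .
\end{equation}
Wherever these inequalities hold, they force $|z-a|>1/(4C_a)$. Choose finitely many points $a$ such that the balls $B(a,1/(4C_a))$ cover $\{\rho=\epsilon\}$.

By the theorems of Cartan--Thullen and Oka, the common domain of existence of the corresponding functions $h_j$ is a Stein Riemann domain [9, Section 5.4]. It contains a copy of a connected neighborhood of $\Ob$. In it, let $X$ be the component containing $\Ob$ of the set where all the inequalities (\ref{polyhedron}) hold. Then $X$ is Stein. Its projection is connected, contains $\Ob$ and avoids $\{\rho=\epsilon\}$, so it lies in $\{\rho<\epsilon\}$. Thus (R) holds, and Theorem 2 is proved.

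\begin{thebibliography}{99}
\bibitem{1} F. Beatrous and R. M. Range, On holomorphic approximation in weakly pseudoconvex domains, Pacific J. Math. 89 (1980).
\bibitem{2} E. Bedford and J. E. Forn\ae ss, Domains with pseudoconvex neighborhood systems, Invent. Math. 47 (1978).
\bibitem{3} B. Berndtsson, A smoothly bounded pseudoconvex domain in $\C^2$ where $L^\infty$ estimates for $\db$ don't hold, Ark. Mat. 31 (1993).
\bibitem{4} D. Catlin, Boundary behavior of holomorphic functions on pseudoconvex domains, J. Differential Geom. 15 (1980).
\bibitem{5} J.-P. Demailly, Mesures de Monge--Amp\`ere et mesures pluriharmoniques, Math. Z. 194 (1987).
\bibitem{6} K. Diederich and J. E. Forn\ae ss, Pseudoconvex domains: an example with nontrivial Nebenh\"ulle, Math. Ann. 225 (1977).
\bibitem{7} J. E. Forn\ae ss, F. Forstneri\v c and E. F. Wold, Holomorphic approximation: the legacy of Weierstrass, Runge, Oka--Weil, and Mergelyan, in: Advancements in Complex Analysis, Springer, 2020.
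\bibitem{8} J. E. Forn\ae ss and A. Nagel, The Mergelyan property for weakly pseudoconvex domains, Manuscripta Math. 22 (1977).
\bibitem{9} L. H\"ormander, An Introduction to Complex Analysis in Several Variables, 3rd ed., North-Holland, 1990.
\bibitem{10} L. H\"ormander and J. Wermer, Uniform approximation on compact sets in $\C^n$, Math. Scand. 23 (1968).
\bibitem{11} N. Kerzman and J.-P. Rosay, Fonctions plurisousharmoniques d'exhaustion born\'ees et domaines taut, Math. Ann. 257 (1981).
\bibitem{12} J. J. Kohn, Global regularity for $\db$ on weakly pseudo-convex manifolds, Trans. Amer. Math. Soc. 181 (1973).
\bibitem{13} R. M. Range, Integral kernels and H\"older estimates for $\db$ on pseudoconvex domains of finite type in $\C^2$, Math. Ann. 288 (1990).
\bibitem{14} E. J. Straube, Lectures on the $L^2$-Sobolev Theory of the $\db$-Neumann Problem, European Mathematical Society, 2010.
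\bibitem{15} T. Yu, On the log-hyperconvexity index of pseudoconvex H\"older domains in $\C^n$, arXiv preprint, February 2024.
\end{thebibliography}

\end{document}
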